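# The density conjecture for activated random walk in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for every dimension and every sleep rate, the stationary density of driven-dissipative activated random walk on large subsets of $\mathbb Z^d$ converges to the critical density of the fixed-energy model. Upward deviations are exponentially unlikely in the volume. We deduce the hockey-stick conjecture, cutoff on Euclidean balls, the spherical limit shape of the point-source aggregate, and a sharp transition from fast to exponentially slow stabilization on the torus. On the lattice, these results were previously known only for $d=1$.

## 1. Introduction

Fix $d\ge1$ and $\lambda\in(0,\infty)$, and put $p=\lambda/(1+\lambda)$. In activated random walk (ARW), active particles perform simple random walks at rate 1. An active particle that is alone falls asleep at rate $\lambda$, and it wakes when another particle arrives. On $\mathbb Z^d$ there is a critical density $\rho_c=\rho_c(d,\lambda)$. An ergodic configuration of active particles fixates if its density is below $\rho_c$, and stays active if its density is above $\rho_c$ [RS, RSZ].

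The *driven chain* lives on a finite set $V\subset\mathbb Z^d$. At each step we add an active particle at a uniform site and stabilize, killing particles that leave $V$. Let $\pi_V$ be the stationary law, and let $N_V$ be the number of particles in a sample from $\pi_V$. The *density conjecture* says that $N_V/|V|\to\rho_c$ as $V$ grows. This is the basic prediction of the theory that explains self-organized criticality through an absorbing-state phase transition [DMVZ]. See [R, LS] for its formulation for ARW and for the companion conjectures treated below.

### Previous results

For $d=1$, Hoffman, Johnson and Junge proved the density conjecture, its analogues for the point source and the cycle, and the hockey-stick conjecture [HJJ1, HJJ2]. Forien found a second proof of the density conjecture [F]. Cutoff was proved in [HJJM], and local density estimates in [JJM]. The complete graph is treated in [JMT, JKM2].

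For $d\ge2$, the following was known.

- The critical density satisfies $0<\rho_c<1$ [ST, T, AFG], and $\rho_c=p+p(1-p)/(2d)+O(d^{-2})$ as $d\to\infty$ [JKM1].
- Subcritical configurations lose a vanishing fraction of their particles from a large box [RT]. This gives the lower bound in the density conjecture.
- The driven chain on a Euclidean ball mixes by time $(1+o(1))|V|$ [LL].
- Stabilization on the torus is exponentially slow at sufficiently high densities below 1 [FG, AFG].

To my knowledge, even the existence of a limiting stationary density was open for every $d\ge2$.

### New results

Write $\partial V$ for the set of sites outside $V$ that have a neighbor in $V$.

**Theorem 1 (density conjecture).** Let $d\ge1$ and $\lambda\in(0,\infty)$.

(a) For every $\varepsilon>0$ there are $\theta>0$ and $C_\varepsilon<\infty$ such that, for every finite $V\subset\mathbb Z^d$,
$$\mathbf E\,e^{\theta N_V}\le \exp\big(\theta(\rho_c+\varepsilon)|V|+C_\varepsilon|\partial V|\big).$$

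(b) If $|\partial V_k|/|V_k|\to0$, then $N_{V_k}/|V_k|\to\rho_c$ in probability.

In particular, the expansion in [JKM1] also describes the stationary density.

**Theorem 2 (hockey stick).** Suppose $|\partial V_k|/|V_k|\to0$, and let $(\eta_t)$ be the driven chain on $V_k$ started empty. For every $T<\infty$,
$$\max_{t\le T|V_k|}\left|\frac{|\eta_t|}{|V_k|}-\min\Big(\frac t{|V_k|},\rho_c\Big)\right|\to0\quad\text{in probability.}$$

**Theorem 3 (cutoff).** Let $V_k$ be connected sets with $|V_k|\to\infty$, and let $\tau_k$ be the exit time of simple random walk from $V_k$. Suppose that
$$\min_{x\in V_k}\mathbf E_x\tau_k\big/\log^3|V_k|\to\infty .$$
This holds for discrete Euclidean balls. Then, for every $\delta\in(0,1)$, the total variation mixing time of the driven chain is $t_{\rm mix}(\delta)=(\rho_c+o(1))|V_k|$.

Let $\mathbb B(s)\subset\mathbb R^d$ be the open Euclidean ball of volume $s$ centered at the origin.

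**Theorem 4 (limit shape).** Let $d\ge2$, and stabilize $n$ active particles started at the origin of $\mathbb Z^d$. For every $\varepsilon\in(0,1)$, with probability tending to 1, the set of visited sites contains $\mathbb B((1-\varepsilon)n/\rho_c)\cap\mathbb Z^d$ and is contained in $\mathbb B((1+\varepsilon)n/\rho_c)$. The empirical measure of the final positions, rescaled by $n^{-1/d}$, converges weakly in probability to the uniform law on $\mathbb B(1/\rho_c)$.

**Theorem 5 (torus).** Start ARW on $(\mathbb Z/n\mathbb Z)^d$ with i.i.d. Poisson$(\rho)$ active particles. The following hold with probability tending to 1.

- If $\rho<\rho_c$, at most $(\log n)^{15}$ jumps are made from each site.
- If $\rho>\rho_c$, at least $e^{cn^d}$ jumps are made, where $c=c(d,\lambda,\rho)>0$.

### Method

We treat stable odometers, called *barriers* below, as supersolutions of an elliptic equation. Section 3 shows that a barrier can be bent by an arbitrary function $\phi$, at the price of changing the density by $\Delta\phi$. Section 4 takes minima of bent barriers to obtain a finite-size criterion for fixation.

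Section 5 contains the main argument. If large boxes could retain a density above $\rho_c$ with probability bounded away from zero, they would act as obstacles. These obstacles would pin the odometer at a density strictly above $\rho_c$, which is impossible. Section 6 upgrades this to an exponential bound, and Sections 7–10 derive the remaining statements.

Pinning by a minimum of local supersolutions around sparse obstacles is an idea of Dirr, Dondl and Scheutzow [DDS]. The principle that fluctuations at one scale force a gain at a larger scale appears in stochastic homogenization [AS]. Lemma 3.1 is a quantitative relative of the embedding argument of [RSZ].

## 2. Preliminaries

In Sections 2–6, the constants $c,C,L_0$ depend only on $d$, and $L_0$ is sufficiently large. Later, constants may also depend on the fixed parameters. We write $\mathbb N=\{0,1,\dots\}$, $\bar V=V\cup\partial V$, $|\sigma|=\sum_x\sigma(x)$, and
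$$s_L=\exp(-L^{1/5}).$$

### 2.1 Green's function

Let $\Delta f(x)=\frac1{2d}\sum_{y\sim x}(f(y)-f(x))$, so that $\Delta|x|^2=1$. For finite $V$, let $G_Vf$ be the solution of $-\Delta g=f$ on $V$ with $g=0$ off $V$. Its kernel $G_V(x,y)$ is the Green's function of the killed walk. Since $G_V(x,x)/2d$ is an effective resistance,
$$G_V(y,x)\le G_V(x,x)\le 2d\,\operatorname{dist}(x,V^c),\tag{2.1}$$
where dist is graph distance.

Let $Q_L=(-L,L)^d\cap\mathbb Z^d$. An *$L$-cube* is a translate of $Q_L$. If $V$ lies in an $L$-cube, then
$$G_V(x,y)\le 2dL,\qquad G_V1\le dL^2,\qquad \sum_yG_V(x,y)^2\le 2d^2L^3.\tag{2.2}$$
If $V$ is an $L$-cube, then
$$G_Vf\text{ is }CL\|f\|_\infty\text{-Lipschitz on }\mathbb Z^d.\tag{2.3}$$
To see this, extend $G_Vf$ by odd reflections to a periodic function $g$ with $|\Delta g|\le\|f\|_\infty$. Write $g=e^{L^2\Delta}g-\int_0^{L^2}e^{t\Delta}\Delta g\,dt$, and use $\|\nabla e^{t\Delta}F\|_\infty\le Ct^{-1/2}\|F\|_\infty$.

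### 2.2 Barriers

We use the standard site-wise construction and its abelian and monotonicity properties [R, Section 2]. Let $Y_x(k)$, $k\ge1$, be the target of the $k$th jump instruction at $x$. For $k\ge0$, let the *mark* $\xi_x(k)$ be 1 if some sleep instruction at $x$ is preceded by exactly $k$ jump instructions, and 0 otherwise. All these variables are independent. The $Y_x(k)$ are uniform neighbors of $x$, and the marks are Bernoulli$(p)$.

For $w:\bar V\to\mathbb N$ and $x\in V$, define the net inflow
$$Dw(x)=\sum_{y\sim x}\#\{1\le k\le w(y):Y_y(k)=x\}-w(x).$$
It is nondecreasing in $w(y)$ for each $y\ne x$. Given $\sigma:V\to\mathbb Z$, we call $w$ a **barrier for $\sigma$ on $V$** if
$$\sigma(x)+Dw(x)\le\xi_x(w(x))\qquad\text{for all }x\in V.$$
Both $\sigma$ and the left side may be negative, and $w$ need not vanish on $\partial V$.

Now let $\sigma:V\to\mathbb N$ be a configuration of active particles, and let $b:\partial V\to\mathbb N$. Add to $\sigma$ the particles sent into $V$ by the first $b(y)$ jump instructions at each $y\in\partial V$, and stabilize in $V$. The *odometer* $u_V^{\sigma,b}$ counts the jumps made from each site of $V$, and equals $b$ on $\partial V$. The final configuration is
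$$\eta_V^{\sigma,b}=\sigma+Du_V^{\sigma,b}\in\{0,1\}^V.$$
When $b=0$ we omit it and extend the odometer by zero. Random initial configurations are always independent of the stacks. "Poisson$(\rho)$" means i.i.d. Poisson with mean $\rho$.

**Lemma 2.1.**

(a) (Least action.) The odometer $u_V^{\sigma,b}$ is a barrier for $\sigma$. It is at most every barrier $w$ for $\sigma$ on $V$ with $w\ge b$ on $\partial V$.

(b) (Restriction.) Let $U\subset V$ and $b=u_V^\sigma|_{\partial U}$. Then $u_V^\sigma=u_U^{\sigma,b}$ and $\eta_V^\sigma=\eta_U^{\sigma,b}$ on $U$.

(c) (Gluing.) Let $w_i$ be finitely many barriers for $\sigma$ on sets $V_i$, and put $w(x)=\min\{w_i(x):x\in\bar V_i\}$. Suppose that at each $x\in W$ the minimum is attained by some $i$ with $x\in V_i$. Then $w$ is a barrier for $\sigma$ on $W$.

*Proof.* (a) If a particle ends asleep at $x$, a sleep instruction was used there after the last jump. So the odometer is a barrier.

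For minimality, consider the first time in a legal toppling sequence that some $x\in V$ is about to make jump number $w(x)+1$. At that time $x$ holds at most $\sigma(x)+Dw(x)\le\xi_x(w(x))$ particles. So it holds exactly one, and a sleep instruction has been executed at $x$ with no later jump from $x$. The site was occupied when that instruction was executed. Since no particle has left, the particle was alone then, and none has arrived since. It is therefore asleep, a contradiction.

(b) By (a), $u_U^{\sigma,b}\le u_V^\sigma$ on $U$. Replacing $u_V^\sigma$ by $u_U^{\sigma,b}$ on $U$ then gives a barrier on $V$, so equality holds.

(c) For such $x$ and $i$ we have $w(x)=w_i(x)$, and $w\le w_i$ at the neighbors of $x$. Hence $Dw(x)\le Dw_i(x)$. ∎

We use the following known results. Two more are stated where they are needed, in Sections 8 and 9.

* **(F1)** Let $\sigma$ be Poisson$(\rho)$ and $u_\infty=\lim_{V\uparrow\mathbb Z^d}u_V^\sigma$. Almost surely, $u_\infty(0)$ is finite if $\rho<\rho_c$ and infinite if $\rho>\rho_c$ [RS, RSZ]. Moreover $0<\rho_c<1$ [RS, ST, T, HRR, AFG].
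* **(F2)** If $\rho<\rho_c$, then $\mathbf E[\sigma(0)+Du_\infty(0)]=\rho$ [AG].
* **(F3)** If $\sigma\ge1$ on $V$ is deterministic, then $\eta_V^\sigma$ has law $\pi_V$ [LL]. This also holds for proper subsets of a torus.

By (F3), for deterministic $b$, the configuration $\eta_V^{1,b}$ has law $\pi_V$ conditionally on all stacks outside $V$.

### 2.3 Explorations and noise

An *exploration* reads jump instructions one at a time, always the first unread one at some site, and stops almost surely. Its choices may depend on what it has read and on independent randomness, but not on the marks. Its *counter* $v(x)$ is the number of instructions read at $x$.

Given the exploration, the *shifted stacks* $Y_x(v(x)+\cdot)$ and $\xi_x(v(x)+\cdot)$ have the original law. The following is immediate from the definitions.

> **Stacking rule.** Suppose $\sigma+Dv\le\sigma'$ on $V$, and $w$ is a barrier for $\sigma'$ in the stacks shifted by $v$. Then $v+w$ is a barrier for $\sigma$.

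Define the noise $Z_V(v)=G_V(Dv-\Delta v)$. Then
$$Dv=\Delta\big(v-Z_V(v)\big)\quad\text{on }V.\tag{2.4}$$
In particular, for $u=u_V^\sigma$ and $\eta=\eta_V^\sigma$,
$$u=G_V(\sigma-\eta)+Z_V(u).\tag{2.5}$$
For $f:V\to\mathbb R$ and $g=G_Vf$, summation by parts gives
$$\langle f,Z_V(v)\rangle=\sum_{y\in\bar V}\sum_{k=1}^{v(y)}\big[g(Y_y(k))-g(y)-\Delta g(y)\big].\tag{2.6}$$
If $v$ is a counter, these terms are martingale increments when listed in the order they are read. The same holds if $v$ is an odometer, after conditioning on the marks and the initial configuration.

By Hoeffding's lemma, an increment at $y$ has exponential moment at most $\exp\big(\frac12\sum_{z\sim y}(g(z)-g(y))^2\big)$. Also $\sum_y\sum_{z\sim y}(g(z)-g(y))^2=4d\langle f,G_Vf\rangle$. Keeping only the increments with $k\le H$, we obtain, for every counter or odometer $v$ and every $H\in\mathbb N$,
$$\mathbf E\exp\langle f,Z_V(v\wedge H)\rangle\le\exp\big(2dH\langle f,G_Vf\rangle\big).\tag{2.7}$$

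Walking all particles out of $V$ produces a barrier. So $u_V^\sigma$ is at most the occupation measure of independent killed walks started from $\sigma$. Let $A\subset V$ and $\beta\ge\max G_V1$. The time $T_A$ that a walk from $x$ spends in $A$ satisfies $\mathbf E_xT_A^k\le k!\,\beta^{k-1}G_V1_A(x)$ for $k\ge1$. Hence $\mathbf E_xe^{T_A/2\beta}\le1+G_V1_A(x)/\beta$. For deterministic $\sigma$ this gives
$$\mathbf E\exp\Big(\frac1{2\beta}\sum_{A}u_V^\sigma\Big)\le\exp\Big(\frac1\beta\sum_AG_V\sigma\Big).\tag{2.8}$$

**Lemma 2.2.** Let $L\ge L_0$, let $V$ lie in an $L$-cube, and let $0\le\rho\le1$.

(a) If $v$ is a counter or odometer and $H\le2L^{9/4}$, then $\mathbf P\big(\|Z_V(v\wedge H)\|_\infty>\frac14L^{7/4}\big)\le s_L$.

(b) If $\sigma$ is Poisson$(\rho)$, then $\mathbf P\big(\|G_V(\sigma-\rho)\|_\infty>\frac14L^{7/4}\big)\le s_L$.

(c) If $\sigma$ is Poisson$(\rho)$ or $\{0,1\}$-valued, then $\|u_V^\sigma-G_V(\sigma-\eta_V^\sigma)\|_\infty\le L^{7/4}$ with probability at least $1-3s_L$.

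*Proof.* For (a), apply (2.7) to multiples of $\delta_x$ and use (2.2). This gives the bound $CL^d\exp(-cL^{1/4})$. Part (b) follows from Bernstein's inequality and (2.2).

For (c), we have $G_V\sigma\le2dL^2$ except with probability $s_L$. Given this, (2.8) for singletons shows that $\max u_V^\sigma\le L^{9/4}$ except with probability $s_L$. Now use (a) and (2.5). ∎

## 3. Bending barriers

The first lemma shows that the random operator $D$ can imitate $\Delta$. It assumes no regularity of the data.

**Lemma 3.1 (transfer).** Let $L\ge L_0$ and let $V$ lie in an $L$-cube. Let $\sigma,\sigma':V\to\mathbb Z$ and $\phi:\bar V\to[0,L^{9/4}]$ be deterministic, with $\sigma+\Delta\phi\le\sigma'$ on $V$. There is an exploration of the stacks in $\bar V$ whose counter satisfies, with probability at least $1-s_L$,
$$\phi\le v\le\phi+2L^{7/4}\ \text{ on }\bar V,\qquad\sigma+Dv\le\sigma'\ \text{ on }V.$$

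*Proof.* Put $\mu=\sigma'-\sigma-\Delta\phi\ge0$. Round each $\mu(x)$ up or down independently, preserving its mean. By Hoeffding's inequality and (2.2), some outcome $\tau:V\to\mathbb N$ satisfies $\|G_V(\tau-\mu)\|_\infty\le\frac14L^{7/4}$. Fix such a $\tau$.

Let $\phi_0$ be harmonic on $V$ with boundary values $\lceil\phi+L^{7/4}\rceil-\phi$. Set
$$\psi=\phi+\phi_0+G_V(\tau-\mu),\qquad f=\sigma+\tau-\sigma'.$$
Then $f$ is integer-valued, $\psi$ is integer-valued on $\partial V$, and $f+\Delta\psi=0$ on $V$. Moreover
$$\tfrac34L^{7/4}\le\psi-\phi\le\tfrac54L^{7/4}+1.$$

Let $H=\lfloor2L^{9/4}\rfloor$. First read $\psi(y)$ instructions at each $y\in\partial V$. Then, while some $x\in V$ has $f(x)+Dv(x)\ge1$ and $v(x)<H$, read one more instruction at $x$. This stops with $v\le H$. At the end, for $x\in V$,
$$v(x)<H\ \Rightarrow\ f(x)+Dv(x)\le0,\qquad v(x)>0\ \Rightarrow\ f(x)+Dv(x)\ge0.$$

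By Lemma 2.2(a), with probability at least $1-s_L$, the noise $Z=Z_V(v)$ satisfies $|Z|\le\frac14L^{7/4}$. On this event,
$$0\le\phi<\psi+Z\le\phi+2L^{7/4}<H.$$
The function $w=v-\psi-Z$ vanishes on $\partial V$, and $\Delta w=f+Dv$ by (2.4). Where $w>0$ we have $v>0$, so $\Delta w\ge0$. Where $w<0$ we have $v<H$, so $\Delta w\le0$. Thus $\sum_Vw\Delta w\ge0$, which forces $w=0$. Therefore $v=\psi+Z$ and $\sigma+Dv=\sigma'-\tau\le\sigma'$. ∎

For $\sigma$ Poisson$(\rho)$, define
$$q(L,\rho,h)=\mathbf P\big(\max u^\sigma_{Q_L}>h\big).$$
This is nondecreasing in $L$ and $\rho$, and nonincreasing in $h$.

**Lemma 3.2 (bending).** Let $L\ge L_0$, $0\le\rho\le1$ and $h\ge0$, and let $V$ lie in an $L$-cube. Let $\sigma:V\to\mathbb Z$ and $\phi:\bar V\to[0,\frac12L^{9/4}]$ be deterministic. Suppose that
$$\sigma+\Delta(\phi+g)\le\rho\ \text{ on }V\quad\text{for some }g\text{ with }|g|\le L^{7/4}.$$
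Then, with probability at least $1-q(L,\rho,h)-2s_L$, there is a barrier $w$ for $\sigma$ on $V$ with
$$\phi\le w\le\phi+h+6L^{7/4}\quad\text{on }\bar V.$$

*Proof.* Sample an independent Poisson$(\rho)$ configuration $\sigma'$, and put $g'=G_V(\sigma'-\rho)$. Except with probability $s_L$, we have $|g'|\le L^{7/4}$. In that case $\phi'=\phi+g-g'+2L^{7/4}$ lies between $\phi$ and $\phi+4L^{7/4}$, and $\sigma+\Delta\phi'\le\sigma'$.

Apply Lemma 3.1 to $\phi'$, conditionally on $\sigma'$, to get a counter $v$. Let $u'$ be the odometer of $\sigma'$ on $V$ in the shifted stacks. The probability that $\max u'>h$ is at most $q(L,\rho,h)$. By the stacking rule, we may take $w=v+u'$. ∎

We say that $\sigma$ is **$\rho$-flat** on an $L$-cube $U$ if $g=G_U(\sigma-\rho)$ satisfies $|g|\le L^{7/4}$. Since $\sigma+\Delta g=\rho$ on $U$, Lemma 3.2 treats such a configuration as if it were the constant $\rho$.

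## 4. A finite-size criterion for fixation

**Lemma 4.1.** Let $L\ge L_0$, $h\ge6L^{7/4}$, and $\gamma:=4h/L^2\le\rho\le1$.

(a) Let $W$ and $S$ be finite sets such that every point of $\bar W$ is within Euclidean distance $L/2$ of $S$. Let $\sigma$ be deterministic, integer-valued, and $(\rho-\gamma)$-flat on $z+Q_L$ for each $z\in S$. With probability at least $1-|S|\,(q(L,\rho,h)+2s_L)$, there is a barrier for $\sigma$ on $W$ that is at most $3h$ on $\bar W$.

(b) There is $C_1=C_1(d)\ge1$ such that
$$q(4L,\rho-\gamma,12h)\le C_1\,q(L,\rho,h)^2+C_1s_L.$$

*Proof.* (a) With the stated probability, Lemma 3.2 gives a barrier $w_z$ on each cube $z+Q_L$ with
$$\gamma|x-z|^2\le w_z(x)\le\gamma|x-z|^2+2h.$$
Thus $w_z\ge4h$ on the boundary of its cube, and $w_z\le3h$ within distance $L/2$ of $z$. Apply Lemma 2.1(c).

(b) We make two attempts, at different heights in the stacks. Take $W=Q_{4L}$ and $S$ as in (a), with $|S|\le C$. Let $\sigma$ be Poisson$(\rho-\gamma)$, and regard $k=\lfloor3h\rfloor+1\le L^2$ as a constant counter. Since $G_UDk=Z_U(k)$, Lemma 2.2 shows that, except with probability $Cs_L$, both $\sigma$ and $\sigma+Dk$ are $(\rho-\gamma)$-flat on every $z+Q_L$.

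Let $A_1$ be the event that $\sigma$ has a barrier on $W$ with all values less than $k$. Let $A_2$ be the same event for $\sigma+Dk$ in the stacks shifted by $k$. Both $A_1$ and $\sigma+Dk$ are determined by $\sigma$, the $Y_x(j)$ with $j\le k$, and the $\xi_x(j)$ with $j<k$. The shifted stacks are independent of these variables. Applying (a) twice gives
$$\mathbf P(A_1^c\cap A_2^c)\le C\big(q(L,\rho,h)+s_L\big)^2+Cs_L.$$
On $A_1\cup A_2$, the stacking rule and least action give $\max u_W^\sigma<2k\le12h$. ∎

**Proposition 4.2 (finite-size criterion).** There is $q_*=q_*(d)>0$ with the following property. Suppose that $L\ge L_0$, $h\ge6L^{7/4}$, $\rho\le1$, $\rho':=\rho-16h/L^2>0$, and $q(L,\rho,h)\le q_*$. Then:

(i) $q(n,\rho',n^{9/5})\le\exp(-n^{1/7})$ for all sufficiently large $n$;

(ii) $\rho'\le\rho_c$.

*Proof.* (i) Put $L_j=4^jL$, $h_j=12^jh$, $\rho_0=\rho$ and $\rho_{j+1}=\rho_j-4h_j/L_j^2$. Since $\sum_j(3/4)^j=4$, we have $\rho_j>\rho'$. Since $4^{7/4}<12$, we have $h_j\ge6L_j^{7/4}$. Hence $q_j=q(L_j,\rho_j,h_j)$ satisfies $q_{j+1}\le C_1q_j^2+C_1s_{L_j}$.

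Take $q_*=1/(2eC_1)$. For $L_0$ large, induction gives
$$q_j\le(2C_1)^{-1}\exp(-4^{j/6}).$$
Since $12<4^{9/5}$, monotonicity gives (i) for $L_{j-1}<n\le L_j$ and $j$ large.

(ii) Let $\sigma$ be Poisson$(\rho'')$, where $0<\rho''<\rho'$. Put $\phi_n(x)=n^{-1/10}|x|^2$, so that $\rho''+\Delta\phi_n\le\rho'$ for large $n$. We apply (i), Lemma 2.2(b), Lemma 3.2 and Borel–Cantelli. Almost surely there is $j_0$ such that, for each $n=2^j$ with $j\ge j_0$, there is a barrier $w_n$ for $\sigma$ on $Q_n$ with
$$\phi_n\le w_n\le\phi_n+2n^{9/5}.$$

On $\partial Q_n$ we have $\phi_n-\phi_{2n}\ge cn^{19/10}$. After increasing $j_0$, it follows that $w_{2n}<w_n$ on $\partial Q_n$. By gluing, $\min_{j_0\le j\le J}w_{2^j}$ is a barrier on $Q_{2^J}$ for every $J\ge j_0$. Therefore $u_\infty(0)\le w_{2^{j_0}}(0)<\infty$. By (F1), $\rho''\le\rho_c$. ∎

**Corollary 4.3.** If $0<\rho<\rho_c$, then $q(n,\rho,n^{9/5})\le\exp(-n^{1/7})$ for all sufficiently large $n$.

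*Proof.* Fix $\rho_1\in(\rho,\rho_c)$. By Proposition 4.2, it suffices to show that $q(L,\rho_1,aL^2)\to0$ for $a=(\rho_1-\rho)/16$.

Let $u$ and $\eta$ be the odometer and final configuration on $Q_L$ at density $\rho_1$. By Lemma 2.2, with probability tending to 1, $u$ is within $2L^{7/4}$ of $G_{Q_L}(\rho_1-\eta)$. This function is $CL$-Lipschitz by (2.3). Also, uniformly in $x$,
$$\mathbf P(u(x)>L)\le\mathbf P(u_\infty(0)>L)\to0.$$
Apply this at the boundedly many points of a $\delta L$-net. With probability tending to 1 we get $\max u\le C\delta L^2$. Since $\delta>0$ is arbitrary, the claim follows. ∎

## 5. A large box cannot retain excess density

We first relate mass to potential. For $0<a\le1$, put
$$\chi(x)=\min\Big(1,\frac{(L-|x|_\infty)_+}{aL}\Big),\qquad\mu=-\Delta\chi\ \text{ on }Q_L.$$
The function $\chi$ is concave on $[-L,L]^d$ and vanishes off $Q_L$. So $\mu\ge0$ and $\chi=G_{Q_L}\mu$. Summing over boundary edges gives $\sum\mu\le CL^{d-2}/a$. Also $\sum_{Q_L}(1-\chi)\le CaL^d$. Hence, whenever $|f|\le1$,
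$$\sum_{Q_L}f\le\langle\mu,G_{Q_L}f\rangle+CaL^d,\qquad\text{where }\mu\ge0,\quad\sum\mu\le\frac{CL^{d-2}}a.\tag{5.1}$$

**Proposition 5.1.** For every $\varepsilon>0$, $\ \mathbf P\big(N_{Q_L}\ge(\rho_c+\varepsilon)|Q_L|\big)\to0$ as $L\to\infty$.

*Proof.* Suppose that the probability stays bounded away from zero along a sequence of $L$. All limits below are taken along this sequence. Write $B(x,R)=\{y\in\mathbb Z^d:|y-x|\le R\}$.

Apply (5.1) with $f=\eta-\rho_c$ and $a$ small. There is $\kappa\in(0,1)$ such that $|\eta|\ge(\rho_c+\varepsilon)|Q_L|$ implies $\max G_{Q_L}(\eta-\rho_c)\ge4\kappa L^2$. By (2.3) and the pigeonhole principle, there are constants $r,\delta\in(0,1)$ and deterministic points $x_L$ such that
$$\pi_{Q_L}\Big(G_{Q_L}(\eta-\rho_c)\ge3\kappa L^2\text{ on }B(x_L,rL)\Big)\ge\delta.\tag{5.2}$$
This ball lies in $Q_L$, because the potential vanishes outside $Q_L$.

Let $K$ be a large integer, chosen in terms of $d,\rho_c,\kappa,r,\delta$ and fixed before $L\to\infty$. Put
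$$\gamma=\tfrac12\kappa r^d(2K)^{-d-2},\qquad\rho=\rho_c+\gamma,\qquad n=K^{d+2}L,\qquad M=2dL^2.$$
We may assume that $\rho\le1$, $\gamma<\rho_c$ and $d\gamma\le\kappa/2$. We will show that $q(n,\rho,M)\le q_*$ for large $L$.

For $y\in3L\mathbb Z^d\cap Q_{2n}$, define
$$U_y=y+Q_L,\qquad z_y=y+x_L,\qquad A_y=\{x\in\mathbb Z^d:rL<|x-z_y|<2KL\}.$$
The number of indices $y$ stays bounded as $L\to\infty$. Let $\sigma$ be Poisson$(\rho)$. With probability $1-o(1)$, it is $\rho$-flat on all the cubes $U_y$ and $z_y+Q_{2KL}$. Condition on such a $\sigma$. The estimates below are uniform in this choice.

**Step 1: obstacles.** Call $y$ *good* if there is a barrier $w_y$ for $\sigma$ on $U_y$ with
$$w_y\ge M\ \text{ on }\partial U_y,\qquad w_y\le M-2\kappa L^2\ \text{ on }B(z_y,rL).\tag{5.3}$$
These events are independent, because the sets $\bar U_y$ are disjoint. We claim that each has probability at least $\delta/2$ for large $L$.

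Write $G=G_{U_y}$ and $\phi=M-G(1-\sigma)$. Then $\sigma+\Delta\phi=1$ on $U_y$. By flatness and (2.2), $0\le\phi\le L^{9/4}$. Let $v$ be the counter from Lemma 3.1 with $\sigma'=1$. Let $u'$ and $\eta'$ be the odometer and final configuration obtained from one particle per site of $U_y$, in the shifted stacks. By (F3), $\eta'$ has law $\pi_{U_y}$.

By Lemma 3.1 and Lemma 2.2(c), with probability $1-o(1)$, the function $w_y=v+u'$ is a barrier for $\sigma$, is at least $M$ on $\partial U_y$, and satisfies
$$w_y\le M+G(\sigma-\eta')+3L^{7/4}\le M-G(\eta'-\rho_c)+\gamma dL^2+4L^{7/4}.$$
The claim now follows from (5.2).

**Step 2: the obstacles are dense.** Each point of $L\mathbb Z^d\cap[-n,n]^d$ has at least $cK$ indices $y$ within distance $KL/2$. Hence, except with probability $CK^{d(d+2)}(1-\delta/2)^{cK}$,
$$\text{every }x\in Q_n\text{ has a good }y\text{ with }|x-z_y|\le KL.\tag{5.4}$$
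For $K$ large, the exceptional probability is at most $q_*/2$.

**Step 3: barriers between the obstacles.** On $\bar A_y$, put
$$\phi_y(x)=M-\kappa L^2\Big(\frac{rL}{|x-z_y|}\Big)^d.$$
For large $L$ this lies in $[0,M]$. The continuum Laplacian of $|x|^{-d}$ is $2d|x|^{-d-2}$. So Taylor's theorem gives, uniformly on $A_y$,
$$\Delta\phi_y(x)=-\kappa r^d\big(|x-z_y|/L\big)^{-d-2}+o(1)\le-2\gamma+o(1).$$
Thus $\rho+\Delta\phi_y\le\rho_c-\gamma/2$ for large $L$.

Apply Lemma 3.2 and Corollary 4.3 at scale $2KL$ and density $\rho_c-\gamma/2$. With probability $1-o(1)$, every $A_y$ carries a barrier $w'_y$ for $\sigma$ with
$$\phi_y\le w_y'\le\phi_y+o(L^2).$$

**Step 4: gluing.** Suppose that (5.4) and the event of Step 3 both hold. Let $w$ be the minimum of all $w_y$ and $w_y'$ with $y$ good, in the sense of Lemma 2.1(c). By (5.3) and (5.4),
$$w\le M-\kappa(r/K)^dL^2+o(L^2)\quad\text{on }Q_n.$$
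For large $L$, no barrier attains this minimum at a point of $Q_n$ on its own boundary:

* On $\partial U_y$, we have $w_y\ge M>w$.
* On the outer boundary of $A_y$, we have $w'_y\ge M-\kappa(r/2K)^dL^2>w$.
* The inner boundary of $A_y$ lies in $B(z_y,rL)$. There $w_y'\ge M-\kappa L^2-o(L^2)>w_y$.

So $w$ is a barrier on $Q_n$, and it is at most $M$ there.

It follows that $q(n,\rho,M)\le q_*/2+o(1)$. Also $M\ge6n^{7/4}$ for large $L$. Proposition 4.2(ii) now gives
$$\rho_c\ge\rho-\frac{16M}{n^2}=\rho_c+\tfrac12\kappa r^d(2K)^{-d-2}-32d\,K^{-2d-4}.$$
This is false for large $K$. ∎

## 6. The exponential bound

Sub-cubes of a large cube are independent when the odometer on their boundaries is prescribed. We will take a union bound over approximate boundary values. The next lemma shows that few approximations are needed.

**Lemma 6.1.** Let $n\ge L_0$, $V=Q_n$, $u=u_V^1$, $n^{-1/16}\le a\le1$ and $0\le t\le|V|$. There is a deterministic family $\mathcal F$ of functions $b:\bar V\to\mathbb N$ with
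$$\log|\mathcal F|\le Ca^{-2d-1}+tn^{-1/6}$$
such that, with probability at least $1-3e^{-t}$,
$$\sum u\le4dn^2|V|\qquad\text{and}\qquad b\le u\le b+a^2n^2\ \text{ for some }b\in\mathcal F.$$

*Proof.* Put $H=\lfloor n^{9/4}\rfloor$ and $m=\lfloor tn^{-1/5}\rfloor$, so that $(m+1)n^{1/5}\ge t$. Drop the subscript $V$. By (2.5),
$$u=G(1-\eta)+\big[Z(u)-Z(u\wedge H)\big]+Z(u\wedge H).$$
We approximate the three terms separately.

*First term.* It is bounded by $dn^2$ and is $Cn$-Lipschitz. Record its values to precision $ca^2n^2$ on a grid of spacing about $ca^2n$. This determines it to within $a^2n^2/4$, with at most $\exp(Ca^{-2d-1})$ possibilities.

*Second term.* Use (2.8) with $\beta=dn^2$. Taking $A=V$ gives
$$\mathbf P\Big(\sum u>4dn^2|V|\Big)\le e^{-|V|}\le e^{-t}.$$
A union bound over sets $A$ of size $m+1$ gives
$$\mathbf P\big(\#\{u>H\}>m\big)\le\Big(|V|\,e^{1-H/(2dn^2)}\Big)^{m+1}\le e^{-(m+1)n^{1/5}}\le e^{-t}.$$
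Off these two events, the second term is determined by at most $m$ sites together with $2d$ integers for each. These integers count the jumps with index above $H$ along each edge, and each is at most $4dn^2|V|$. So there are at most $n^{Cm}$ possibilities.

*Third term.* Write $X=Z(u\wedge H)$ and $\Theta=4dH$. Define
$$\Phi(f)=\langle f,X\rangle-\tfrac\Theta2\langle f,Gf\rangle.$$
By (2.7), $\mathbf Ee^{\Phi(f)}\le1$ for each deterministic $f$.

Put $s=n^{7/4}/(2dn\Theta)$ and start from $f=0$. While some $x$ has $|X(x)-\Theta Gf(x)|>n^{7/4}$, add $\pm s\delta_x$ to $f$, with the sign of $X(x)-\Theta Gf(x)$. Since $G(x,x)\le2dn$, each step increases $\Phi$ by at least
$$sn^{7/4}-\Theta s^2dn=\frac{n^{7/2}}{4dn\Theta}\ge cn^{1/4}.$$
At most $(2|V|)^{m+1}$ functions $f$ can be reached in $m+1$ steps. So the probability that the procedure makes $m+1$ steps is at most
$$\big(2|V|e^{-cn^{1/4}}\big)^{m+1}\le e^{-t}.$$
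Otherwise, $X$ is within $n^{7/4}$ of one of at most $(2|V|+1)^m$ deterministic functions $\Theta Gf$.

Since $a^2n^2\ge n^{15/8}$, the sum $F$ of the three approximations is within $a^2n^2/3$ of $u$. Take $b=\max(0,\lceil F-a^2n^2/3\rceil)$. The bound on $|\mathcal F|$ follows from $Cm\log n\le tn^{-1/6}$. ∎

Define
$$\Lambda_L(\theta)=\frac{\log\mathbf E\exp(\theta N_{Q_L})}{\theta(2L)^d}.$$

**Lemma 6.2.** If $L\ge L_0$, $L^{-1/16}\le a\le1$ and $0<\theta\le L^{-1/3}$, then
$$\Lambda_{2L}(\theta)\le\Lambda_L(\theta)+Ca+\frac{Ca^{-2d-1}}{\theta L^d}.$$

*Proof.* Apply Lemma 6.1 with $n=2L$ and $t=\theta|Q_n|$, and write $\eta=\eta_{Q_n}^1$. Removing the coordinate hyperplanes from $Q_n$ leaves $2^d$ nonadjacent $L$-cubes $U$. For fixed $b\in\mathcal F$, condition on the stacks outside these cubes. By (F3), the configurations $\eta_U^{1,b}$ are then independent with laws $\pi_U$.

Suppose that the event of Lemma 6.1 holds with this $b$, and write $u^b=u_U^{1,b}$. By least action, $u^b\le u$ on $\bar U$. By (2.4),
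$$\eta-\eta_U^{1,b}=\Delta F\ \text{ on }U,\qquad F=u-u^b-Z_U(u)+Z_U(u^b).$$
The function $F+G_U\Delta F$ is harmonic on $U$, and its boundary values are $u-b\le a^2n^2$. Hence
$$G_U(\eta-\eta_U^{1,b})\le a^2n^2+Z_U(u)-Z_U(u^b).$$
Applying (5.1), translated to $U$, gives
$$\sum_U\eta\le|\eta_U^{1,b}|+CaL^d+\langle\mu,Z_U(u)\rangle-\langle\mu,Z_U(u^b)\rangle.$$

Each of the last two inner products is the final value of a martingale (2.6) with $g=\chi$. Its increments are at most $2/(aL)$ in absolute value, and on the present event it makes at most $CL^{d+2}$ steps. By Azuma's maximal inequality, the probability that such a martingale exceeds $aL^d$ in absolute value within $CL^{d+2}$ steps is at most
$$2\exp(-ca^4L^d)\le2\exp(-cL^{d-1/4}).$$
There are at most $2^{d+1}|\mathcal F|$ of these martingales, and $t+\log|\mathcal F|\le CL^{d-1/3}$. So the probability that any of them does this is at most $e^{-t}$.

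The hyperplanes contain at most $CL^{d-1}\le CaL^d$ sites. Thus, with probability at least $1-4e^{-t}$,
$$|\eta|\le CaL^d+\max_{b\in\mathcal F}\sum_U|\eta_U^{1,b}|.$$
Since $e^{\theta|\eta|}\le e^t$ always,
$$\mathbf Ee^{\theta N_{Q_{2L}}}\le4+|\mathcal F|\,e^{C\theta aL^d}\big(\mathbf Ee^{\theta N_{Q_L}}\big)^{2^d}.$$
The second term is at least 1. Take logarithms, divide by $\theta(4L)^d$, and use $n^{-1/6}\le a$. ∎

To pass to arbitrary sets, we delete sites one at a time.

**Lemma 6.3.** Let $x\in V$, and let $F\ge0$ be a function on $\{0,1\}^{V\setminus\{x\}}$. Then
$$\mathbf E_{\pi_V}F\le2G_V(x,x)\,\mathbf E_{\pi_{V\setminus\{x\}}}F.$$

*Proof.* Let $\zeta_k=\eta^{1,b}_{V\setminus\{x\}}$, where $b=k\delta_x$. Let $u_j$ and $\eta_j$ be the odometer and final configuration of $1+j\delta_x$ on $V$, and put $T_j=u_j(x)$. By (F3), $\zeta_k$ has law $\pi_{V\setminus\{x\}}$ and $\eta_j$ has law $\pi_V$. By restriction, $\eta_j=\zeta_{T_j}$ off $x$.

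The odometers $u_j$ are nondecreasing in $j$. If $T_{j+2}=T_j$, then $\eta_{j+2}(x)\ge\eta_j(x)+2$, which is impossible. So the sequence $(T_j)$ takes each value at most twice, and
$$\sum_{j=1}^mF(\eta_j)\le2\sum_{k=0}^{T_m}F(\zeta_k).$$

Now $T_m$ is at most the number of visits to $x$ by independent killed walks started from $1+m\delta_x$. By the law of large numbers, $\mathbf P\big(T_m>m(G_V(x,x)+\delta)\big)\to0$ for each $\delta>0$. Since $F$ is bounded,
$$m\,\mathbf E_{\pi_V}F\le2m\big(G_V(x,x)+\delta\big)\mathbf E_{\pi_{V\setminus\{x\}}}F+o(m).$$
Divide by $m$, let $m\to\infty$, and then let $\delta\to0$. ∎

**Proof of Theorem 1(a).** Fix $\alpha\in(0,1)$. For a large integer $\ell$, put
$$\theta=\alpha^{-2d-2}\ell^{-d},\qquad \ell_j=2^j\ell,\qquad a_j=\alpha/(j+1)^2.$$
The variable $\theta N_{Q_\ell}$ is bounded uniformly in $\ell$. So Proposition 5.1 gives $\Lambda_\ell(\theta)\le\rho_c+\alpha$ for large $\ell$.

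Let $J$ be the first index with $\ell_J\ge\ell^{d+1}$, and put $L=\ell_J$. For large $\ell$ and all $j<J$, we have $a_j\ge\ell_j^{-1/16}$. We also have $\theta\le\ell_j^{-1/3}$, because $(d+1)/3<d$. Iterating Lemma 6.2 gives
$$\Lambda_L(\theta)\le\rho_c+\alpha+C\alpha\sum_{j\ge0}\Big[(j+1)^{-2}+(j+1)^{4d+2}2^{-jd}\Big]\le\rho_c+C\alpha.$$
Since $\theta L\ge\ell$ and $L\le2\ell^{d+1}$, we may also assume that $\log(8deL)\le\alpha\theta L$ and $\theta\le1$. Fix such an $\ell$.

Tile $\mathbb Z^d$ by the cells $2Lz+(-L,L]^d$. Given a finite $V$, let $W$ be the union of the cubes $2Lz+Q_L$ whose cells lie in $V$. These cubes are nonadjacent, so
$$\mathbf Ee^{\theta N_W}\le\exp\big(\theta(\rho_c+C\alpha)|V|\big).$$
A cell that meets both $V$ and $V^c$ contains a point of $\partial V$. Hence
$$|V\setminus W|\le\frac{d|V|}{2L}+(2L)^d|\partial V|.$$

Delete the sites of $V\setminus W$ in order of increasing first coordinate. When $x$ is deleted, one of the $2L$ sites preceding it in the first direction has first coordinate congruent to $L$ modulo $2L$. That site lies outside the current set. By (2.1), the current Green's function at $(x,x)$ is at most $4dL$. Lemma 6.3 therefore gives
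$$\mathbf Ee^{\theta N_V}\le(8dLe^\theta)^{|V\setminus W|}\,\mathbf Ee^{\theta N_W}\le\exp\big(\theta(\rho_c+C\alpha)|V|+C_L|\partial V|\big).$$
Here $C$ depends only on $d$, and $C_L$ depends only on $d$ and $L$. Choose $\alpha$ with $C\alpha\le\varepsilon$. ∎

## 7. Convergence of the density and the hockey stick

We use a standard monotonicity argument; compare [F].

**Lemma 7.1.** If $0\le\sigma\le\sigma'$, then $|\eta_V^\sigma|$ is stochastically dominated by $|\eta_V^{\sigma'}|$. In particular, it is dominated by $N_V$.

*Proof.* Walk the particles of $\sigma'-\sigma$ out of $V$, and then stabilize $\sigma$ in the shifted stacks. This gives a barrier for $\sigma'$ that vanishes on $\partial V$. The number of particles it retains has the law of $|\eta_V^\sigma|$. The true odometer is no larger, so it ejects no more particles. For the last claim, take $\sigma'=\sigma+1$ and use (F3). ∎

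**Proof of Theorem 1(b).** The upper bound follows from part (a) and Markov's inequality.

For the lower bound, let $\sigma$ be Poisson$(\rho)$ with $\rho<\rho_c$. If $V\supset Q_R$, then $u_{Q_R}^\sigma\le u_V^\sigma\le u_\infty$. By (F1) and (F2), $\mathbf E\eta_V^\sigma(0)\to\rho$ as $R\to\infty$, uniformly over such $V$. For fixed $R$, all but $o(|V_k|)$ sites $x\in V_k$ satisfy $x+Q_R\subset V_k$. So the expected number of particles lost from $V_k$ is $o(|V_k|)$, and
$$|\eta_{V_k}^\sigma|/|V_k|\to\rho\quad\text{in probability.}\tag{7.1}$$
Apply Lemma 7.1 and let $\rho\uparrow\rho_c$. ∎

**Proof of Theorem 2.** By the abelian property, $\eta_t$ is the stabilization of $t$ uniformly placed active particles. Clearly $|\eta_t|\le t$. By Lemma 7.1, Theorem 1(a) and a union bound, with probability tending to 1 we have $|\eta_t|\le(\rho_c+\varepsilon)|V_k|$ for all $t\le T|V_k|$.

Now fix $s>0$ and $0<\rho<\min(s,\rho_c)$. We can couple $t=\lceil s|V_k|\rceil$ uniform particles to contain a Poisson$(\rho)$ configuration with probability tending to 1. By (7.1) and Lemma 7.1, $|\eta_t|\ge(\rho-\varepsilon)|V_k|$ with probability tending to 1. Since $|\eta_{t+1}|\le|\eta_t|+1$, applying this on a fine finite grid of values of $s$ gives the uniform lower bound. ∎

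We also need a local bound. The union bound in its proof was used in dimension one in [JJM].

**Lemma 7.2.** Let $\varepsilon,\theta,C_\varepsilon$ be as in Theorem 1(a). For every active configuration $\sigma$, every $U\subset V$, every $H\in\mathbb N$ and every $r\ge0$,
$$\mathbf P\Big(\max u_V^\sigma\le H,\ \sum_U\eta_V^\sigma\ge(\rho_c+\varepsilon)|U|+r\Big)\le(H+1)^{|\partial U|}e^{C_\varepsilon|\partial U|-\theta r}.$$

*Proof.* On this event, restriction gives $\eta_V^\sigma|_U=\eta_U^{\sigma,b}$ for some $b\in\{0,\dots,H\}^{\partial U}$. For each fixed $b$, condition on the stacks outside $U$ and apply Lemma 7.1 and Theorem 1(a). ∎

## 8. Cutoff: proof of Theorem 3

Write $V=V_k$, $n=|V|$ and $G=G_V$, so that $\mathbf E_x\tau_k=G1(x)$.

For the ball $\{|x|<R\}$, we have $G1(x)\ge R^2-|x|^2$. Considering one step toward the origin gives $G1\ge cR$ throughout the ball. So the hypothesis holds for balls.

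**Lower bound.** Summing $-\Delta G1=1$ over $V$ gives $n\ge\frac1{2d}|\partial V|\min_VG1$. Hence $|\partial V|/n\to0$. A chain started empty has at most $t$ particles at time $t$. Theorem 1(b) therefore gives $t_{\rm mix}(\delta)\ge(\rho_c-o(1))n$.

**Upper bound.** We use [HJJM, Theorem 1.2]. Let $V$ be connected, and let $\tau^*$ be the largest exit time among independent walks started one from each site. For every configuration $\zeta$ and every $m\ge1$, the total variation distance from the law of the stabilization of $\zeta$ to $\pi_V$ is at most
$$m\,\mathbf P(\text{some site never holds an active particle})+\mathbf P(\tau^*\ge m).$$

By (2.1), $\mathbf E\tau^*\le2dn^3$, so we take $m=n^4$. Fix a small $\varepsilon>0$, and let $\sigma$ consist of $t=\lceil(\rho_c+3\varepsilon)n\rceil\le n$ uniformly placed active particles. Adding an initial sleeping configuration only enlarges the visited set. It therefore suffices to prove, uniformly in $x\in V$, that
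$$\mathbf P(x\text{ is not visited when }\sigma\text{ is stabilized})\le Cn^{-9}.\tag{8.1}$$

Let $\eta=\eta_V^\sigma$ and $g=G(x,\cdot)$. By (2.8) with $\beta=2dn^2$, we have $\max u_V^\sigma\le n^3$ except with probability $Ce^{-cn}$. Apply Lemma 7.2 to the at most $n$ nonempty level sets $U=\{g>s\}$, $s\ge0$. With probability at least $1-Cn^{-9}$, all of them satisfy
$$\sum_U\eta\le(\rho_c+\varepsilon)|U|+C|\partial U|\log n.$$
Integrating over $s$ gives
$$\langle g,\eta\rangle\le(\rho_c+\varepsilon)\|g\|_1+C\log n\sum_{\{y,z\}}|g(y)-g(z)|,\tag{8.2}$$
where the sum runs over edges meeting $V$.

To bound this sum, test $-\Delta g=\delta_x$ against $\log(1+ng)$. This gives
$$\sum_{\{y,z\}}\frac{(g(y)-g(z))^2}{n^{-1}+g(y)+g(z)}\le2d\log(1+ng(x))\le C\log n.$$
By Cauchy–Schwarz, the last term of (8.2) is at most $C(\|g\|_1\log^3n)^{1/2}$. By hypothesis this is $o(\|g\|_1)$, since $\|g\|_1=G1(x)$.

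Let $h=g/g(x)$, so that $h(y)$ is the probability that a killed walk from $y$ hits $x$. We have shown that, with probability at least $1-Cn^{-9}$,
$$\langle h,\eta\rangle\le(\rho_c+2\varepsilon)\|h\|_1.\tag{8.3}$$
Also $\|g\|_1\ge c\operatorname{dist}(x,V^c)^2\ge c\,g(x)^2$ by (2.1). Hence $\|h\|_1\ge c\|g\|_1^{1/2}$, and so $\|h\|_1/\log n\to\infty$ uniformly in $x$.

We finish with the ghost-particle argument of [LBG]. After stabilization, let every remaining particle continue walking until it leaves $V$. The $t$ complete trajectories are independent random walks from uniform starting points. The number $X$ that hit $x$ is binomial, with mean at least $(\rho_c+3\varepsilon)\|h\|_1$. Given $\eta$, the number $X'$ that hit $x$ during the continuation is a sum of independent Bernoulli variables with mean $\langle h,\eta\rangle$.

If $x$ was not visited during stabilization, then $X=X'$. By (8.3) and Chernoff's bound, this has probability at most $Cn^{-9}+2e^{-c\|h\|_1}$. This proves (8.1). ∎

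## 9. The limit shape: proof of Theorem 4

First topple only sites that hold at least two particles. This is internal DLA. It ends with one active particle at each site of a set $A$ with $|A|=n$, and it visits exactly $A$. The shape theorem of [LBG] gives a sequence $\delta_n\to0$ such that, with probability tending to 1,
$$\mathbb B((1-\delta_n)n)\cap\mathbb Z^d\subset A\subset\mathbb B((1+\delta_n)n).$$
The unused instructions have their original law. So we may start from $1_A$, for a deterministic sequence of such sets $A$.

Put $R=n^{1/d}$. Fix $M$ with $\mathbb B(3/\rho_c)\subset(-M/2,M/2)^d$. Let $L=\lceil MR\rceil$, $V=Q_L$, $u=u_V^{1_A}$ and $\eta=\eta_V^{1_A}$.

For $s>0$ and $0<\rho<1$, let $\Psi_{s,\rho}$ be the radial $C^1$ function on $\mathbb R^d$ that vanishes outside $\mathbb B(s/\rho)$ and solves
$$\tfrac1{2d}\nabla^2\Psi_{s,\rho}=\rho1_{\mathbb B(s/\rho)}-1_{\mathbb B(s)}.$$
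By the divergence theorem, it is strictly decreasing in the radius inside $\mathbb B(s/\rho)$. So it is positive there.

**Outer bound.** Fix $\varepsilon\in(0,\frac12)$ and put $B=\mathbb B((1+\varepsilon)n/\rho_c)$. Choose $s>1$ and $\rho<\rho_c$ with $s/\rho<(1+\varepsilon)/\rho_c$. Let $\Psi$ be a sufficiently fine mollification of $\Psi_{s,\rho}$, and put $\phi=R^2\Psi(\cdot/R)$. Then $\phi\ge0$, $\phi$ vanishes outside $B$, and $1_A+\Delta\phi\le\rho+o(1)$.

By Lemma 3.2 and Corollary 4.3, with probability at least $1-2\exp(-L^{1/7})$,
$$u\le h:=2L^{9/5}\quad\text{outside }B.$$
Let $m(x)=\mathbf Eu(x)$. By (2.8), $\mathbf Eu(x)^2\le CL^4$. So Cauchy–Schwarz gives, for $x\notin B$ and large $n$,
$$m(x)\le h\,\mathbf P(u(x)>0)+\beta,\qquad\beta=\exp(-L^{1/8}).$$

We next use the weak stabilization inequality of [ST], which also underlies [JKM1]:
$$\mathbf P(\eta(x)=1)\ge p\,\mathbf P(u(x)>0).$$
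To prove it, topple legally, but topple $x$ only when it holds at least two particles. If $x$ never holds a particle, then $u(x)=0$. Otherwise this procedure ends with one active particle at $x$. With probability $p$, the next instruction puts it to sleep and completes the stabilization.

By Wald's identity, $\mathbf E\eta=1_A+\Delta m$ on $V$. Hence $\Delta m\ge\frac ph(m-\beta)$ on $V\setminus B$. It follows that $F=(m-\beta)_+$ satisfies $\Delta F\ge\frac phF$ on all of $\mathbb Z^d\setminus B$.

Let $(X_j)$ be simple random walk, and let $T$ be its hitting time of $B$. Then $(1+p/h)^{-j}F(X_j)$, stopped at $T$, is a submartingale. Take $j=\lfloor L^{19/10}\rfloor$ and $x\notin\mathbb B((1+2\varepsilon)n/\rho_c)$. Since $x$ is at distance at least $cL$ from $B$,
$$F(x)\le CL^2\big[(1+p/h)^{-j}+\mathbf P_x(T\le j)\big]\le CL^2\exp(-cL^{1/10}).$$
Sum $m(x)\le F(x)+\beta$ over such $x\in V$. With probability tending to 1, $u$ vanishes outside $\mathbb B((1+2\varepsilon)n/\rho_c)$. On this event no particle leaves $V$, so stabilization in $V$ agrees with stabilization in $\mathbb Z^d$. Since $\varepsilon$ is arbitrary, the outer bound follows.

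**Uniformity.** Let $\nu_n=\frac1n\sum_x\eta(x)\delta_{x/R}$. Fix a cube $\mathcal C\subset(-M,M)^d$. By (2.8), $\max u\le L^3$ with probability tending to 1. Apply Lemma 7.2 to $U=R\mathcal C\cap\mathbb Z^d$. For every $\varepsilon>0$, with probability tending to 1,
$$\nu_n(\mathcal C)\le(\rho_c+\varepsilon)\operatorname{vol}(\mathcal C).$$
Thus every subsequential limit in law of $\nu_n$ is almost surely a probability measure with density at most $\rho_c$, supported on the closure of $\mathbb B(1/\rho_c)$. The uniform law is the only such measure.

**Inner bound.** By Lemma 2.2(c), $u=G_V(1_A-\eta)+o(R^2)$ uniformly, with probability tending to 1. By (2.2) and (2.3), the functions $R^{-2}G_V(1_A-\eta)(R\,\cdot)$ are uniformly bounded and uniformly Lipschitz.

Along any sequence for which $\nu_n$ tends to the uniform law, every uniform limit of these functions vanishes on the boundary of $[-M,M]^d$. It also solves, in distributions, the equation defining $\Psi_{1,\rho_c}$. By uniqueness for the Dirichlet problem, it equals $\Psi_{1,\rho_c}$. Hence
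$$\max_{x\in V}\big|R^{-2}u(x)-\Psi_{1,\rho_c}(x/R)\big|\to0\quad\text{in probability.}$$
The limit is bounded away from zero on $\mathbb B((1-\varepsilon)/\rho_c)$, which gives the inner bound. ∎

## 10. The torus: proof of Theorem 5

Write $\mathbb T=(\mathbb Z/n\mathbb Z)^d$. The proofs of Lemmas 2.1, 6.3 and 7.1 apply unchanged to proper subsets of $\mathbb T$. The proof of Lemma 2.1 also applies to $\mathbb T$ itself: every barrier bounds the odometer, and a finite odometer is the least barrier.

**The case $\rho<\rho_c$.** Take $L=\lceil\log^8n\rceil$, $h=L^{9/5}$ and $\gamma=4h/L^2\to0$. By Corollary 4.3 and monotonicity, $q(L,\rho+\gamma,h)\le\exp(-L^{1/7})$ for large $n$. This bound and $s_L$ are both $o(n^{-d})$.

With probability tending to 1, the initial configuration is $\rho$-flat on every $L$-cube of $\mathbb T$. Lemma 4.1(a) uses only barriers on $L$-cubes, so it applies with $W=S=\mathbb T$. With probability tending to 1, it gives a barrier bounded by $3h\le(\log n)^{15}$.

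**The case $\rho>\rho_c$.** Let $V=\mathbb T\setminus\{0\}$ and $\varepsilon=(\rho-\rho_c)/3$. Delete from $V$ the at most $dn^{d-1}$ sites with a zero coordinate. What remains is a box. By Lemma 6.3, (2.1) and Theorem 1(a),
$$\mathbf Ee^{\theta N_V}\le\exp\big(\theta(\rho_c+\varepsilon)n^d+Cn^{d-1}\log n\big).$$
So $\mathbf P\big(N_V\ge(\rho_c+2\varepsilon)n^d\big)\le e^{-2cn^d}$ for some $c>0$ and all large $n$.

With probability tending to 1, the initial configuration satisfies $|\sigma|-1\ge(\rho_c+2\varepsilon)n^d$. Suppose that the system stabilizes after exactly $k$ jumps from $0$. By restriction, $|\eta_V^{\sigma,k\delta_0}|\ge|\sigma|-1$. For each fixed $k$, Lemma 7.1 gives
$$\mathbf P\big(|\eta_V^{\sigma,k\delta_0}|\ge(\rho_c+2\varepsilon)n^d\big)\le e^{-2cn^d}.$$
A union bound over $0\le k\le e^{cn^d}$ completes the proof. ∎
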